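\documentclass{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calT}{\mathcal{T}}

\title{Minimum degree and matchings in linear hypergraphs\\ up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
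\maketitle

\begin{abstract}
Im and Lee showed that an $n$-vertex linear $k$-uniform hypergraph with minimum degree $n/k+\omega(1)$ has a matching that misses $o(n)$ vertices. For $k=3$ we reduce the error to an absolute constant, for every value of the minimum degree: each linear $3$-uniform hypergraph $H$ has a matching with at least $\min\{\delta(H),n/3\}-C$ edges. This is best possible apart from the value of $C$. The analogous statement fails for every $k\ge4$, where $\Omega(\log^{k-3}n)$ vertices may have to stay uncovered even if the minimum degree is almost the largest possible. For these $k$ we prove the bound with a polynomial saving in the error term.
\end{abstract}

\section{Introduction}\label{sec:intro}

A large part of extremal graph theory asks which spanning structures are forced by a minimum degree condition. The model result is due to Dirac~\cite{Dirac}. In terms of the matching number $\nu$, it gives $\nu(G)\ge\min\{\delta(G),\lfloor n/2\rfloor\}$ for every $n$-vertex graph $G$. There are many extensions to dense $k$-uniform hypergraphs, or \emph{$k$-graphs}, such as the codegree theorem of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}.

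The problem is rather different when the host is \emph{linear}, meaning that no two edges have more than one common vertex. Here even the most structured hosts are difficult. The nibble theorem of Alon, Kim and Spencer~\cite{AKS} leaves $n^{1/2+o(1)}$ vertices uncovered in a Steiner triple system, or in the $3$-graph of a Latin square. Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY} obtained $O(\log n/\log\log n)$ in both cases. Montgomery~\cite{Mont} then proved that every large Steiner triple system has a matching missing at most four vertices, and that every Latin square of large order $m$ has a partial transversal with $m-1$ cells. The last two works also cover certain pseudorandom hosts. For $k\ge4$, Kang, K\"uhn, Methuku and Osthus~\cite{KKMO} improved the exponent of~\cite{AKS} for almost regular hosts.

A minimum degree condition gives neither regularity nor pseudorandomness. Im and Lee~\cite{IL} proved that nevertheless a large linear $k$-graph $H$ with $\delta(H)\ge n/k+C(\ve,k)$ has a matching missing at most $\ve n$ vertices, and that $n/k$ is the correct asymptotic threshold. In view of the bound for graphs and of Montgomery's theorems, one may hope for much more.

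\begin{question}\label{ques:main}
For which $k$ is there a constant $C_k$ such that every $n$-vertex linear $k$-graph $H$ satisfies $\nu(H)\ge\min\{\delta(H),n/k\}-C_k$?
\end{question}

\subsection{Main theorems}

We show that such a constant exists if and only if $k\le3$. Our main result is the positive part.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every $n$-vertex linear $3$-graph $H$ satisfies
\[
\nu(H)\ge\min\{\delta(H),n/3\}-C.
\]
In particular, if $\delta(H)\ge n/3$, then $H$ has a matching that misses at most $3C$ vertices.
\end{theorem}

This is sharp up to the constant for all degrees, since $d$ rows of a Latin square form a linear $3$-graph with $\delta=d$ and $\nu\le d$. Cyclic Latin squares of even order show that $C\ge1$. Latin squares and Steiner triple systems satisfy $\delta\ge n/3$, so Theorem~\ref{thm:main} contains both of Montgomery's theorems up to the value of the constant. Our proof does not use those theorems.

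For larger $k$, we also cover the whole range of degrees, with an error term of the form known for Steiner systems~\cite{KKMO}.

\begin{theorem}\label{thm:general}
For every $k\ge4$ there is $\eta_k>0$ such that every $n$-vertex linear $k$-graph $H$ satisfies
\[
\nu(H)\ge\min\{\delta(H),n/k\}-O_k\bigl(n^{1-\frac1{k-1}-\eta_k}\bigr).
\]
\end{theorem}

This error cannot be made bounded, even when the minimum degree is close to the trivial upper bound $(n-1)/(k-1)$.

\begin{proposition}\label{prop:lower}
Let $k\ge4$ and $\ve>0$. For infinitely many $n$ there is an $n$-vertex linear $k$-graph with minimum degree at least $(\frac1{k-1}-\ve)n$ in which every matching misses $\Omega(\log^{k-3}n)$ vertices.
\end{proposition}

\begin{proof}
Fix a finite field $\F$ of characteristic at least $k$ that contains elements $\mu_0,\dots,\mu_{k-1}$ with $\mu_i^{k-2}=(-1)^i\binom{k-1}{i}$. These elements are nonzero. By Wilson's theorem~\cite{Wilson}, for some $r>1/\ve$ there is a family of $k$-subsets of $[r]$, called blocks, that covers each pair exactly once. For large $m$, let $H$ have vertex set $V=[r]\times\F^m$ and edges
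\[
\{(j_i,\mu_i(a+ib)):0\le i\le k-1\},
\]
where $\{j_0<\dots<j_{k-1}\}$ is a block and $a,b\in\F^m$. Two vertices of an edge determine the block, $a$ and $b$. Thus $H$ is linear, and it is regular of degree $\frac{r-1}{r(k-1)}|V|$.

Let $D=\binom{m+k-3}{k-2}$, and let $\phi(j,v)\in\F^D$ list the values at $v$ of all monomials of degree $k-2$. Write $\phi(S)$ for the sum of $\phi$ over a set $S$. The $(k-1)$-th finite difference of a polynomial of degree at most $k-2$ vanishes, so $\phi(e)=0$ for every edge $e$. The monomials are linearly independent as functions, so there is a set $Y$ of $D$ vertices with linearly independent images under $\phi$.

For $S\subseteq Y$, let $U_S$ be the set missed by a largest matching of $H-S$. Then $\phi(S)=\phi(V)-\phi(U_S)$, so the $2^D$ sets $U_S$ are distinct. Hence one of them has size at least $D/\log_2(|V|+1)=\Omega(m^{k-3})$. Deleting $S$ lowers each degree by at most $D=o(|V|)$, so the corresponding $H-S$ is as required.
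\end{proof}

The obstruction here is a Reed--Muller code, and the last step is the volume bound for the covering radius of its dual. See Alrabiah and Guruswami~\cite{AG} for the role of this radius in the theory of locally correctable codes.

The proof of Theorem~\ref{thm:main} has three parts. In Section~\ref{sec:reg} we obtain a perfect fractional matching with weights $O(1/n)$ from a Markov chain, which already gives Theorem~\ref{thm:general}. We then remove a small matching so that what remains has a spectral gap. In Section~\ref{sec:abs} we build absorbers that act as many copies of a single vertex. In Section~\ref{sec:paths} we find short alternating paths that use copies of only boundedly many vertices. These parts are combined in Section~\ref{sec:proof}, where switching along the paths drives a potential function down to a constant. Open problems are collected in Section~\ref{sec:remarks}.

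Several ideas come from earlier work. Im and Lee~\cite{IL} also start from a fractional matching. Improving a nibble matching along alternating paths is the method of~\cite{KPSY}. The plan of absorbing pairs from the link of one vertex, and of building such absorbers from gadgets that exchange two pairs, is due to Montgomery~\cite{Mont}. We find the gadgets with Janzer's cycle counting argument~\cite{Janzer}, which was used for a related purpose in~\cite{BMMP}. The main new ingredients are in Sections~\ref{sec:reg} and~\ref{sec:paths}, which take the place of pseudorandomness.

\section{Preliminaries}

\subsection{General notation}

We write $V=V(H)$ and $n=|V|$, and $\Delta_2(H)$ for the largest number of edges through two vertices. A vertex set is \emph{matchable} if it is a union of disjoint edges. A \emph{star} with centre $u$ is a set of edges through $u$ that are otherwise disjoint. For $f\in\R^V$ and $S\subseteq V$, put $f(S)=\sum_{v\in S}f(v)$. The indicator vector of $S$ is $\one_S$, and $\calR(H)$ is the real span of the vectors $\one_e$ with $e\in E(H)$. Given edge weights $x_e\ge0$, the \emph{load} of $v$ is $\sum_{e\ni v}x_e$. If all loads equal $1$, then $x$ is a \emph{perfect fractional matching}.

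From now on, $H$ is a member of a sequence of hypergraphs with $n\to\infty$, and statements are meant for large $n$. Constants, including those in $O(\cdot)$ and $\Omega(\cdot)$, may depend on the sequence but not on the member. Estimates for individual vertices and edges are uniform. For constants, $a\ll b$ means that $a$ is sufficiently small in terms of $b$.

\subsection{Matchings in almost regular hypergraphs}

We use the following special cases of two nibble theorems. The second is \cite[Theorem 1.4]{KKMO}, in the almost regular form proved in Section 7 of that paper.

\begin{theorem}\label{thm:nibble}
Let $k\ge3$, and let $G$ be an $n$-vertex $k$-graph with $\Delta_2(G)=O(1)$ whose degrees are $D\pm D^{3/5}$, where $D=\Theta(n)$.
\begin{enumerate}[(1)]
\item \textup{(Molloy--Reed~\cite{MR})} The edges of $G$ can be partitioned into $D+O(D^{1-1/k}\log^4D)$ matchings.
\item \textup{(Kang--K\"uhn--Methuku--Osthus~\cite{KKMO})} If $k\ge4$, then $G$ has a matching that misses $O(n^{1-1/(k-1)-\eta_k})$ vertices, where $\eta_k>0$ depends only on $k$.
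\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:nibble}
Suppose that a $k$-graph $H$ with $\Delta_2(H)=O(1)$ has a perfect fractional matching $x$ with weights $O(1/n)$. Then some matching of $H$ misses at most $n^{3/4}$ vertices if $k=3$, and $O(n^{1-1/(k-1)-\eta_k})$ vertices if $k\ge4$.
\end{corollary}

\begin{proof}
Take $D=\Theta(n)$ with $Dx_e\le1$ for all $e$, and keep each edge independently with probability $Dx_e$. By the Chernoff bound, Theorem~\ref{thm:nibble} applies to some outcome. For $k=3$, take the largest matching in the partition.
\end{proof}

\subsection{The matrix of a fractional matching}

For a $3$-graph $H$ with edge weights $x$, let $L=L(H,x)=\sum_ex_e\one_e\one_e^{\mathsf T}$. Then $\langle f,Lf\rangle=\sum_ex_ef(e)^2$. If all weights are positive, then the range of $L$ is $\calR(H)$, and its kernel consists of those $f$ with $f(e)=0$ for all edges $e$. If $x$ is a perfect fractional matching, then $L$ has unit diagonal and
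\begin{equation}\label{eq:top}
\langle f,(3I-L)f\rangle=\sum_ex_e\sum_{\{v,w\}\subseteq e}(f(v)-f(w))^2.
\end{equation}
In this case the spectrum lies in $[0,3]$, and $L\one_V=3\one_V$.

\begin{definition}
The pair $(H,x)$ is \emph{smooth} if $\Delta_2(H)=O(1)$ and $x$ is a perfect fractional matching with $0<x_e=O(1/n)$ for all edges $e$. It is \emph{well-conditioned} if, in addition, the nonzero eigenvalues of $L$ are $\Omega(1)$ and the second largest eigenvalue is $3-\Omega(1)$.
\end{definition}

We write $Q^+$ for the pseudoinverse of a symmetric matrix $Q$.

\begin{lemma}\label{lem:sup}
Let $Q$ be a positive semidefinite $n\times n$ matrix with diagonal entries $\Theta(1)$ and all other entries $O(1/n)$. Then $\|g\|_\infty=O(\|Qg\|_\infty+n^{-1/2}\|g\|_2)$ for every $g$. If the nonzero eigenvalues of $Q$ are $\Omega(1)$, then $\|Q^+w\|_\infty=O(\|w\|_\infty)$ for every $w$.
\end{lemma}

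\begin{proof}
The off-diagonal entries contribute $O(n^{-1/2}\|g\|_2)$ to each coordinate of $Qg$, which gives the first bound. It follows that the projection $w_0$ of $w$ onto $\ker Q$ has $\|w_0\|_\infty=O(\|w\|_\infty)$. Now apply the first bound to $g=Q^+w$, for which $Qg=w-w_0$ and $\|g\|_2=O(\|w\|_2)$.
\end{proof}

\begin{lemma}\label{lem:perturb}
Let $(H,x)$ be smooth. Let $H'\subseteq H$ have vertex set $V'$ with $|V\setminus V'|=o(n)$, and suppose that all loads in $H'$ are $1-o(1)$. Put $L'=L(H',x)$.
\begin{enumerate}[(1)]
\item The operator norm of $L-(L'\oplus I)$ is $o(1)$.
\item If $\one_{V'}\in\calR(H')$ and the nonzero eigenvalues of $L'$ are $\Omega(1)$, then $H'$ has a perfect fractional matching $x'$ with $x'_e=(1+o(1))x_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $V'\times V'$ the difference in (1) is nonnegative with row sums $o(1)$. It has $o(n^2)$ other entries, each $O(1/n)$. This proves (1). For (2), let $w=\one_{V'}-\sum_{e\in E(H')}x_e\one_e$ and $g=(L')^+w$. Then $L'g=w$, and $\|g\|_\infty=o(1)$ by Lemma~\ref{lem:sup}. So we may take $x'_e=x_e(1+g(e))$.
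\end{proof}

\begin{corollary}\label{cor:delete}
Let $(H,x)$ be well-conditioned, and let $V'\subseteq V$ satisfy $|V\setminus V'|=o(n)$ and $\one_{V'}\in\calR(H)$. Then $H[V']$ has a matching that misses at most $n^{3/4}$ of its vertices.
\end{corollary}

\begin{proof}
All loads in $H'=H[V']$ are $1-o(1)$, as codegrees are bounded. Let $r=\dim\ker L$. By Lemma~\ref{lem:perturb}(1) and Weyl's inequality, all but at most $r$ eigenvalues of $L'$ are $\Omega(1)$. Restriction to $V'$ maps $\ker L$ into $\ker L'$. This map is injective, because by Lemma~\ref{lem:sup} a nonzero vector in $\ker L$ has $\Omega(n)$ nonzero entries. Hence it is onto, and the nonzero eigenvalues of $L'$ are $\Omega(1)$. It also follows that $\one_{V'}\perp\ker L'$. Now apply Lemma~\ref{lem:perturb}(2) and Corollary~\ref{cor:nibble}.
\end{proof}

\subsection{Other tools}

Besides the Chernoff bound, we use McDiarmid's inequality~\cite{McD}: a function of $\beta$ independent variables, each of which affects it by at most $c$, differs from its mean by more than $t$ with probability at most $2\exp(-2t^2/(\beta c^2))$. We also need the following template.

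\begin{lemma}[Montgomery~\cite{MontTrees}]\label{lem:template}
For every large $m$ there is a bipartite graph of maximum degree at most $100$, with classes $\mathcal X$ and $\mathcal Y\sqcup\mathcal Z$ where $|\mathcal X|=3m$ and $|\mathcal Y|=|\mathcal Z|=2m$, that has a perfect matching between $\mathcal X$ and $\mathcal Y\cup\mathcal Z'$ for every $m$-set $\mathcal Z'\subseteq\mathcal Z$.
\end{lemma}

\section{Regularization}\label{sec:reg}

\subsection{Fractional matchings with small weights}

We first reduce to the critical degree, at the price of relaxing linearity. Call a $k$-graph $H$ \emph{critical} if $n=kd$ for an integer $d$, $\Delta_2(H)\le13k^5$, and every vertex is the centre of a star with $d$ edges.

\begin{lemma}\label{lem:pad}
Let $k\ge3$ and let $H$ be a linear $k$-graph. Suppose that $0\le d\le\min\{\delta(H),n/k\}$ and $d\equiv n\pmod{k-1}$. Then there is a critical $k$-graph $H'$ on $n'\in[n,2n]$ vertices with $d-\nu(H)\le n'/k-\nu(H')$.
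\end{lemma}

\begin{proof}
Add $m=(n-kd)/(k-1)$ new vertices, so that $n'=k(d+m)$. Every added edge will contain a new vertex. Hence $\nu(H')\le\nu(H)+m$, which is the stated inequality.

Start with a star of $d$ edges at each old vertex and an empty star at each new vertex. For each old $u$ and new $w$, add an edge containing $u$ and $w$ to the star at $u$. Add $d+m$ edges to the star at each new vertex. We choose the unspecified vertices of these edges one at a time, outside the star being built, and among the old vertices if its centre is old. There are always at least $n'/k$ candidates.

At most $k(n')^2$ choices are made in total. We avoid the at most $n'/(3k)$ vertices that have already been chosen $3k^2n'$ times, so all degrees stay at most $4k^2n'$. Therefore at most $n'/(3k)$ vertices have codegree at least $12k^5$ with some vertex of the current edge, and we avoid these too. Each pair is prescribed at most once, so $\Delta_2(H')\le12k^5+1$.
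\end{proof}

Let $H$ be critical with $n=kd$. For each $u$, fix a star $E_u$ with centre $u$ and $d$ edges. Let $N_u$ be the set of its vertices other than $u$, and let $S_u=V\setminus N_u$, so that $|S_u|=d$. Let $\pi$ be a stationary distribution of the Markov chain that moves from $u$ to a uniformly random element of $S_u$. Thus $d\pi_v=\sum_{u:\,v\in S_u}\pi_u$, or equivalently
\begin{equation}\label{eq:stat}
d\pi_v+\sum_{u:\,v\in N_u}\pi_u=1\qquad\text{for every }v\in V.
\end{equation}
The next lemma is a primal counterpart of the Farkas lemma argument in~\cite{IL}. Its advantage is the bound on the weights.

\begin{lemma}\label{lem:frac}
The weights $x_e=\sum_{u:\,e\in E_u}\pi_u$ form a perfect fractional matching of $H$ with $x_e\le k^2/n$.
\end{lemma}

\begin{proof}
The left side of \eqref{eq:stat} is the load of $v$. The same equation gives $\pi_v\le1/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
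We may assume that $\min\{\delta(H),n/k\}\ge k$ and that $n$ is large. Apply Lemma~\ref{lem:pad} with the largest admissible $d$, and then apply Lemma~\ref{lem:frac} and Corollary~\ref{cor:nibble} to $H'$.
\end{proof}

\subsection{Creating a spectral gap}

Now let $H$ be a critical $3$-graph, let $x$ be as in Lemma~\ref{lem:frac}, and let $L=L(H,x)$. The matrix $L$ may have tiny positive eigenvalues, for example if $H$ is close to a Latin square. We show that the corresponding eigenvectors are close to step functions.

\begin{lemma}\label{lem:step}
The second largest eigenvalue of $L$ is at most $3-\frac1{12}$. Moreover, if $\|f\|_\infty=O(1)$ and $\langle f,Lf\rangle=o(n)$, then $\|f-f'\|_2^2=o(n)$ for some $f'$ that takes $O(1)$ values.
\end{lemma}

\begin{proof}
For any $f$, put $\mathcal E_u=\sum_{v\in N_u}(f(u)-f(v))^2$ and $\mathcal E=\sum_u\pi_u\mathcal E_u$. By \eqref{eq:top}, $\mathcal E\le\langle f,(3I-L)f\rangle$. Since $|N_u\cap N_{u'}|\ge d$, we have $d(f(u)-f(u'))^2\le2\mathcal E_u+2\mathcal E_{u'}$. Suppose that $\sum_u\pi_uf(u)=0$. Averaging over independent $u,u'$ with law $\pi$ gives $d\sum_u\pi_uf(u)^2\le2\mathcal E$. By \eqref{eq:stat},
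\[
\|f\|_2^2=d\sum_u\pi_uf(u)^2+\sum_u\pi_u\sum_{v\in N_u}f(v)^2\le5d\sum_u\pi_uf(u)^2+2\mathcal E\le12\mathcal E.
\]
This holds on a subspace of codimension one, which proves the first statement.

Now let $f$ be as in the second statement. By the Cauchy--Schwarz inequality, $\sum_ex_e|f(e)|=o(n)$. In particular $f(V)=\sum_ex_ef(e)=o(n)$. Choose $u$ according to $\pi$ and then $u'$ uniformly from $S_u$. The identity
\[
\sum_{e\in E_u}f(e)=df(u)+f(V)-f(S_u)
\]
shows that $\E\bigl|f(u)-\E[f(u')\mid u]\bigr|=o(1)$. As $u'$ also has law $\pi$,
\begin{equation}\label{eq:close}
\E(f(u)-f(u'))^2=2\E\bigl[f(u)(f(u)-f(u'))\bigr]=o(1).
\end{equation}

Call $t\in\R$ \emph{$(c,\rho)$-popular} if $|f(v)-t|\le\rho$ for at least $cn$ vertices $v$. By taking a maximal set of such numbers with gaps larger than $2\rho$, we see that they all lie within $2\rho$ of a set of size at most $1/c$.

Let $\rho\to0$ sufficiently slowly. By \eqref{eq:close}, $f(u)$ is $(1/6,\rho)$-popular with probability $1-o(1)$. So there is a set $Y$ of at most six numbers such that $Z=\{u:\operatorname{dist}(f(u),Y)\le2\rho\}$ has $\pi(Z)=1-o(1)$. The edges that miss $Z$ or have $|f(e)|>\rho$ have total weight $o(n)$. Hence all but $o(n)$ vertices $v\notin Z$ receive load at least $1/2$ from the other edges. For such a vertex $v$, there are $t\in Y$ and $\Omega(n)$ edges $e=\{v,u,v'\}$ with $|f(e)|\le\rho$ and $|f(u)-t|\le2\rho$. They contain $\Omega(n)$ different vertices $v'$, so $-t-f(v)$ is $(\Omega(1),3\rho)$-popular. Thus, outside a set of $o(n)$ vertices, the values of $f$ lie within $6\rho$ of a set of bounded size.
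\end{proof}

The edges responsible for the tiny eigenvalues will be handled by the following rounding lemma. It is essential that it loses only a constant.

\begin{lemma}\label{lem:round}
Let $(H,x)$ be smooth. Suppose that a set of edges of total weight $o(n)$ is divided into $O(1)$ types, and let $x(\tau)$ be the weight of type $\tau$. Then this set contains a matching that has between $x(\tau)-O(1)$ and $x(\tau)$ edges of each type $\tau$.
\end{lemma}

\begin{proof}
Let the total weight be at most $\rho^2n$, where $0<\rho=o(1)$. A vertex is \emph{$\tau$-rich} if it lies in at least $\rho n$ edges of type $\tau$. Its \emph{profile} is the set of types for which it is rich. If an edge of type $\tau$ contains a $\tau$-rich vertex, declare one such vertex its \emph{owner}. Group the owned edges by their type and the profile of their owner. Group the unowned edges by their type and the multiset of profiles of their vertices. There are $O(1)$ groups, so it suffices to find, for each group $G$ of weight $x(G)$, exactly $\lfloor x(G)\rfloor$ edges of its type.

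Treat the unowned groups first, in increasing order of weight, and choose the edges greedily from the group itself. While we treat $G$, only $O(x(G))$ vertices are in use, and each has load $O(\rho)$ in $G$. So an edge of $G$ is always available.

The number of vertices with a given profile equals the total load on them. Hence enough of them remain to reserve, for each owned group $G$, its own $\lfloor x(G)\rfloor$ unused vertices with the profile of its owners. Extend each reserved vertex greedily to an edge of the required type. There are at least $\rho n$ choices, of which $O(\rho^2n)$ meet another used or reserved vertex.
\end{proof}

\begin{lemma}\label{lem:core}
After passing to a subsequence, a critical $3$-graph $H$ contains a matching $M_0$ and a subhypergraph $H'$ that are vertex-disjoint and together miss $O(1)$ vertices, such that $|M_0|=o(n)$ and $(H',x')$ is well-conditioned for some $x'$.
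\end{lemma}

\begin{proof}
Delete the edges of weight zero. This does not change $L$, and it makes $(H,x)$ smooth. Since $\operatorname{tr}\bigl((L-I)^2\bigr)=O(1)$, only $O(1)$ eigenvalues are below $1/2$. Along a subsequence, there is a constant $r\ge0$ such that the $r$ smallest eigenvalues are $o(1)$ and the others are $\Omega(1)$. Let $f_1,\dots,f_r$ be corresponding orthogonal eigenvectors with $\|f_i\|_2^2=n$. Lemma~\ref{lem:sup} gives $\|f_i\|_\infty=O(1)$. By Lemma~\ref{lem:step}, there is a partition $V_1,\dots,V_m$, with $m$ constant, such that each $f_i$ is within $\ell_2$-distance $o(\sqrt n)$ of a \emph{step function}, that is, a function constant on each part.

The \emph{type} of an edge $e$ is the vector $\tau=(|e\cap V_i|)_i$. Along a subsequence, each type is either \emph{common}, with weight $\Omega(n)$, or \emph{rare}, with weight $o(n)$. If $\rho\to0$ sufficiently slowly, then only $o(n)$ vertices receive load more than $\rho$ from rare types. Move them to a new part $V_0$, update the types, and call every type that involves $V_0$ rare. The common types still have weight $\Omega(n)$, and the rare types still have weight $o(n)$.

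Apply Lemma~\ref{lem:round} to the rare types to obtain $M_0$. We have $|V_i|=\sum_\tau\tau_ix(\tau)$. So deleting $O(1)$ vertices from $V\setminus V(M_0)$ gives a set $V'$ with
\begin{equation}\label{eq:sizes}
|V'\cap V_i|=\sum_{\tau\text{ common}}\tau_i\lfloor x(\tau)\rfloor\qquad(0\le i\le m).
\end{equation}
In particular $V'\cap V_0=\emptyset$. Let $H'$ consist of the edges of common type inside $V'$. All its loads are $1-o(1)$, so Lemma~\ref{lem:perturb} applies. Put $L'=L(H',x)$.

Let $\calF$ be the space of step functions on $V'$ given by value vectors $\theta\in\R^m$ with $\tau\cdot\theta=0$ for all common $\tau$. Then $\calF\subseteq\ker L'$, and $\one_{V'}\perp\calF$ by \eqref{eq:sizes}. We claim that $\langle f,L'f\rangle=\Omega(\|f\|_2^2)$ for all $f\perp\calF$.

If not, then along a subsequence there is $f\perp\calF$ with $\|f\|_2^2=n$ and $\langle f,L'f\rangle=o(n)$. Extend $f$ by zero to $V$. By Lemma~\ref{lem:perturb}(1), $\langle f,Lf\rangle=o(n)$. So $f$ is within $o(\sqrt n)$ of the span of $f_1,\dots,f_r$. Hence, on $V'$, it is within $o(\sqrt n)$ of a step function $g$, say with value vector $\theta$. Then $\langle g,L'g\rangle=o(n)$, and so $\tau\cdot\theta=o(1)$ for each common $\tau$. The set of common types does not depend on $n$, so $\theta$ is within $o(1)$ of a vector orthogonal to all of them. Thus $f$ is within $o(\sqrt n)$ of $\calF$, a contradiction.

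It follows that $\ker L'=\calF$, that $\one_{V'}\in\calR(H')$, and that the nonzero eigenvalues of $L'$ are $\Omega(1)$. By Lemmas~\ref{lem:step} and~\ref{lem:perturb}(1), the second largest eigenvalue of $L'$ is at most $3-\frac1{12}+o(1)$. Finally, Lemma~\ref{lem:perturb}(2) gives $x'$, and passing from $x$ to $x'$ changes each eigenvalue by a factor $1+o(1)$.
\end{proof}

\section{Absorbers}\label{sec:abs}

In this section $(H,x)$ is smooth, so $\delta(H)=\Omega(n)$, and $0<\alpha<1/4$ is a constant. Put $\ell=\lceil3/\alpha\rceil$. A \emph{flag} $(b,p)$ consists of a vertex $b$, its \emph{colour}, and a pair $p$ of vertices such that $p\cup\{b\}$ is an edge.

\subsection{Exchanging two pairs}

A \emph{switcher} for disjoint pairs $p,q$ is a set $J$ of at most $18\ell$ vertices, disjoint from $p\cup q$, such that both $J\cup p$ and $J\cup q$ are matchable. We call $p$ and $q$ \emph{exchangeable} if they are disjoint and every set of at most $n^{1-\alpha}$ vertices is avoided by some switcher for them.

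A \emph{ladder} of length $t$ from $(a_0,a_0')$ to $(a_t,a_t')$ consists of distinct vertices $a_0,\dots,a_t$, $a'_0,\dots,a'_t$ and $c_1,\dots,c_t$ such that $e_i=\{a_{i-1},a_i,c_i\}$ and $e'_i=\{a'_{i-1},a'_i,c_i\}$ are edges for all $i$. Its \emph{interior} $J$ consists of its vertices other than $a_0,a_0',a_t,a_t'$. Let $t$ be odd. Then $e_1,e_2',e_3,\dots,e_t$ partition $J\cup\{a_0,a_t\}$, and the other edges partition $J\cup\{a_0',a_t'\}$. We call the ladder \emph{bad} if $\{a_0,a_t\}$ and $\{a_0',a_t'\}$ are not exchangeable.

The Cauchy--Schwarz argument in the next proof is Janzer's~\cite{Janzer}.

\begin{lemma}\label{lem:ladder}
For $t\in\{1,3\}$, there are $o(n^{t+2})$ bad ladders of length $t$.
\end{lemma}

\begin{proof}
Suppose that there are $\Omega(n^{t+2})$ of them along a subsequence. Form a multigraph whose \emph{nodes} are the ordered pairs of vertices and whose edges are the bad ladders, each identified with its reversal. As codegrees are bounded, $O(n^t)$ ladders start at a given node, and $O(n^{t-1})$ of these contain a given vertex outside that node. Let $G$ be the adjacency matrix, and put $h_j=\operatorname{tr}G^{2j}$. The largest eigenvalue of $G$ is $\Omega(n^t)$, so H\"older's inequality gives
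\begin{equation}\label{eq:holder}
h_{\ell-1}\le n^{2/\ell}h_\ell^{1-1/\ell}=O(n^{2/\ell-2t})h_\ell.
\end{equation}

For each bad ladder $\lambda$, fix a set $F_\lambda$ of $O(n^{1-\alpha})$ vertices that contains $V(\lambda)$ and meets every switcher for its pairs $\{a_0,a_t\}$ and $\{a'_0,a'_t\}$. A closed walk of length $2\ell$ has $4\ell$ \emph{pieces}, counted by position: its nodes and the interiors of its ladders. Call the walk \emph{clean} if, for each of its ladders $\lambda$, the set $F_\lambda$ misses all pieces except the three that make up $\lambda$. The pieces of a clean walk are pairwise disjoint. So removing one ladder $\lambda$ from it leaves a ladder of odd length $(2\ell-1)t$ with the same ends as $\lambda$. Its interior is a switcher that avoids $F_\lambda$, which is impossible. Hence no closed walk of length $2\ell$ is clean.

Take such a walk, a ladder $\lambda$ in it, and an offending piece. Traverse the walk starting from that piece, along a shortest arc towards $\lambda$. Up to rotation and reflection, the walk then consists of
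\begin{itemize}
\item a ladder $\mu$ from a node $\mathbf u$ to a node $\mathbf v$,
\item a walk $W$ of length $\ell$ from $\mathbf v$ to a node $\mathbf w$, and
\item a walk of length $\ell-1$ from $\mathbf w$ to $\mathbf u$,
\end{itemize}
where some vertex of $\mu$ outside $\mathbf v$ lies in $\bigcup_{\lambda\in W}F_\lambda$. For given $W$ there are $O(n^{t-\alpha})$ such ladders $\mu$. Summing over these pairs $(\mu,W)$, we get
\begin{align*}
\frac{h_\ell}{4\ell}\le\sum_{(\mu,W)}G^{\ell-1}(\mathbf w,\mathbf u)
&\le\Bigl(\sum_{(\mu,W)}G^\ell(\mathbf v,\mathbf w)\Bigr)^{1/2}\Bigl(\sum_{(\mu,W)}\frac{G^{\ell-1}(\mathbf w,\mathbf u)^2}{G^\ell(\mathbf v,\mathbf w)}\Bigr)^{1/2}\\
&\le\bigl(O(n^{t-\alpha})h_\ell\bigr)^{1/2}\bigl(O(n^t)h_{\ell-1}\bigr)^{1/2}.
\end{align*}
By \eqref{eq:holder}, this is $O(n^{1/\ell-\alpha/2})h_\ell=o(h_\ell)$, a contradiction.
\end{proof}

Let $\rho\to0$ sufficiently slowly. Call a flag $(b,p)$ \emph{flexible} if $p$ is exchangeable with $q$ for all but at most $\rho n$ flags $(b,q)$, and at most $\rho n^4$ bad ladders of length three have $c_2=b$. By Lemma~\ref{lem:ladder}, all but $o(n^2)$ flags are flexible.

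\subsection{Simulating copies of a vertex}

\begin{lemma}\label{lem:gadget}
Let $(b,p_1),\dots,(b,p_r)$ be flexible flags with $1\le r\le100$, and let $F$ be a set of $O(n^{1-2\alpha})$ vertices. Then there is a set $J$ of $O(1)$ vertices, disjoint from $F$ and from all the $p_i$, such that $J\cup p_i$ is matchable for every $i$.
\end{lemma}

\begin{proof}
Add $b$ and the pairs $p_i$ to $F$. For $c,c'\in V$, let $\calT(c,c')$ be the set of sequences $\mathbf a=(a_0,a_1,a_2,a_3)$ such that $\{a_0,a_1,c\}$, $\{a_1,a_2,b\}$ and $\{a_2,a_3,c'\}$ are edges. Each vertex lies in $O(1)$ members of $\calT(c,c')$, so $|\calT(c,c')|=O(n)$. Also $\sum_{c,c'}|\calT(c,c')|=\Omega(n^3)$. By convexity, there are $\Omega(n^{r+2})$ choices of $c,c'$ and $\mathbf a^1,\dots,\mathbf a^r\in\calT(c,c')$. Write $q_i=\{a^i_1,a^i_2\}$ and $q'_i=\{a^i_0,a^i_3\}$.

There are $o(n^3)$ triples $(c,c',\mathbf a)$ whose six vertices are not distinct or meet $F$, or for which $\{a_1,a_2\}$ is not exchangeable with some $p_i$. Each such triple occurs in $O(n^{r-1})$ choices. Two of the sequences intersect in $O(n^{r+1})$ choices. Two of them form a bad ladder with $(c_1,c_2,c_3)=(c,b,c')$ in $O(\rho n^{r+2})$ choices. So there is a choice with $4r+2$ distinct vertices outside $F$ in which each $q_i$ is exchangeable with $p_i$, and $q'_i$ is exchangeable with $q'_{i+1}$ for $i<r$. Choose switchers for these $2r-1$ exchanges in turn, avoiding $F$ and all earlier vertices. Let $J$ consist of the $4r+2$ vertices and the switchers.

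To match $J\cup p_i$, cover $\{c,c'\}\cup q_i\cup q'_i$ by two edges. The switcher for $p_i,q_i$ takes $p_i$, and for $j\ne i$ the switcher for $p_j,q_j$ takes $q_j$. The switcher for $q'_j,q'_{j+1}$ takes $q'_j$ if $j<i$, and $q'_{j+1}$ otherwise.
\end{proof}

The set $A$ in the next lemma behaves like $t$ copies of the vertex $b$.

\begin{lemma}\label{lem:clone}
Let $b$ be the colour of $\Omega(n)$ flexible flags, and let $F$ be a set of $O(n^{1-2\alpha})$ vertices. Let $P$ be a family of pairs $p\subseteq F$ with $(b,p)$ flexible, and let $0\le t\le|P|$ be an integer. Then there is a set $A\subseteq V\setminus F$ of size $O(n^{1-2\alpha})$ with the following property. For every family $P'\subseteq P$ of disjoint pairs, $H[A\cup\bigcup P']$ has a matching that misses $O\bigl(\bigl||P'|-t\bigr|\bigr)$ vertices. In particular, it has a perfect matching if $|P'|=t$.
\end{lemma}

\begin{proof}
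As $|P|=O(|F|)$, we can apply Lemma~\ref{lem:template} with $m=\Theta(n^{1-2\alpha})$ and $m\ge|P|$. Identify $P$ with a subset of $\mathcal Z$, and fix $\mathcal Z_1\subseteq\mathcal Z\setminus P$ of size $m-t$. Greedily identify the elements of $\mathcal Y\cup\mathcal Z_1$ with disjoint pairs outside $F$ that form flexible flags with $b$. For each $j\in\mathcal X$ in turn, apply Lemma~\ref{lem:gadget} to its neighbours in $\mathcal Y\cup\mathcal Z_1\cup P$, avoiding $F$ and everything chosen so far, to obtain a set $J_j$. Let $A$ be the union of the sets $J_j$ and the pairs in $\mathcal Y\cup\mathcal Z_1$.

Given $P'$, choose $P''\subseteq P$ of size $t$ that contains $P'$ or is contained in it. Take a perfect matching of the template between $\mathcal X$ and $\mathcal Y\cup\mathcal Z_1\cup P''$. Cover each $J_j$ together with the pair assigned to $j$, unless that pair lies in $P''\setminus P'$.
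\end{proof}

\section{Alternating paths}\label{sec:paths}

In this section $(H,x)$ is well-conditioned. We write $x(b,p)$ for the weight of the edge $p\cup\{b\}$. For a real function $z$ on the flags, define $\partial z\in\R^V$ by $\partial z(v)=\sum_{(b,p):\,v\in p}z(b,p)$.

\subsection{Choosing the vertices to copy}

Think of $y\in\R^V$ as a demand that we wish to cover. The function $(b,p)\mapsto y(b)x(b,p)$ uses each colour $b$ exactly $y(b)$ times, but its image under $\partial$ is $(L-I)y$. We first show that this side effect can be cancelled with no net use of any colour.

\begin{lemma}\label{lem:flow}
There is a linear map $y\mapsto z_y$ from $\R^V$ to functions on flags with $\|z_y\|_\infty=O(\|y\|_1/n^2)$ and the following property. If $y\in\calR(H)$ and $y(V)=0$, then $\partial z_y=-(L-I)y$ and $\sum_pz_y(b,p)=0$ for every $b\in V$.
\end{lemma}

\begin{proof}
Let $w=(L-I)y$, $g=L^+w$ and $h=(3I-L)^+w$. For a flag $(b,p)$ with $e=p\cup\{b\}$, put
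\[
z_y(b,p)=\tfrac13x_e\bigl(3h(b)-h(e)-g(e)\bigr).
\]
Since $\|w\|_\infty=O(\|y\|_1/n)$, the bound follows from Lemma~\ref{lem:sup}. If $y\in\calR(H)$ and $y(V)=0$, then $w$ has the same two properties, so $Lg=(3I-L)h=w$. Hence
\[
\sum_pz_y(b,p)=\tfrac13\bigl((3I-L)h-Lg\bigr)(b)=0
\]
and
\[
\partial z_y(v)=\tfrac13\sum_{e\ni v}x_e\bigl(h(e)-3h(v)-2g(e)\bigr)=-w(v).\qedhere
\]
\end{proof}

Fix a constant $K\ge\Delta_2(H)$ such that $x_e\le K/n$ and $\|z_y\|_\infty\le K\|y\|_1/n^2$ for all $e$ and $y$. Choose constants
\[
\gamma,\frac1{N_0}\ll\frac1\beta\ll\ve\ll\frac1T\ll\frac1K,
\]
where $\beta$ and $T$ are integers. From now on, flexible flags are defined with $\alpha=1/(20T^2)$. The next lemma shows that boundedly many colours suffice for an approximate cancellation.

\begin{lemma}\label{lem:sample}
There are a set $B_0$ of $\beta$ vertices, an edge $e_0$ and a set $X$ of at most $2n/\beta^2$ vertices with the following properties. Here $B=B_0\cup e_0$, and $\tilde z_y$ equals $(n/\beta)z_y$ on the flags with colour in $B_0$ and is zero elsewhere.
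\begin{enumerate}[label=\textup{(B\arabic*)}]
\item $\|\partial\tilde z_y-\partial z_y\|_1\le\ve\|y\|_1$ whenever $y$ is supported on $B\cup(V\setminus X)$.
\item For each $v\notin X$, the flags $(b,p)$ with $b\in B_0$ and $v\in p$ have total weight at least $\beta/n$.
\item Every flag $(b,p)$ with $b\in B$ and $p\cap X=\emptyset$ is flexible.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the elements $b_1,\dots,b_\beta$ of $B_0$ independently and uniformly, counting repetitions with multiplicity for now. Fix $u\in V$ and let $y=\one_{\{u\}}$. Each coordinate of $\partial\tilde z_y$ is an average of $\beta$ independent variables of absolute value at most $K^2/n$, and its mean is the same coordinate of $\partial z_y$. So the error $\|\partial\tilde z_y-\partial z_y\|_1$ has mean at most $K^2/\sqrt\beta$, and each $b_i$ affects it by at most $2K^2/\beta$. By McDiarmid's inequality, it exceeds $\ve/2$ with probability at most $\beta^{-4}$. For $u=b_i$, we compare with the sample in which $b_i$ is replaced by an independent copy, and find that the error exceeds $\ve$ with probability at most $\beta^{-4}$.

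The weight in (B2) has mean $2\beta/n$, and each $b_i$ affects it by at most $K^2/n$. So it is below $\beta/n$ with probability at most $\beta^{-4}$. Let $X_1$ be the set of vertices for which this happens or the error exceeds $\ve$. Since $o(n^2)$ flags are not flexible, there is a set $X_0$ of $o(n)$ vertices such that every other vertex is the colour of only $o(n)$ such flags.

With positive probability, $|X_1|\le n/\beta^2$, and the $b_i$ are distinct, lie outside $X_0$ and have error at most $\ve$. Fix such an outcome. The edges meeting $X_0\cup X_1$ have total weight less than $n/3$, so some edge $e_0$ avoids this set. Let $X$ be the union of $X_1$ and the pairs of all flags with colour in $B$ that are not flexible. Then (B2) and (B3) hold, and (B1) follows by linearity.
\end{proof}

Extend $H$ to a $3$-graph $\hat H$ as follows. For each $b\in B$ add a new vertex $\hat b$, and add the \emph{clone edge} $p\cup\{\hat b\}$ for each flag $(b,p)$ with $p\cap X=\emptyset$. Let $\hat B$ be the set of new vertices. Each of them lies in at least $n/K-K|X|\ge n/(2K)$ clone edges.

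\subsection{Finding profitable paths}

\begin{definition}
A \emph{pattern} is a sequence $(c_1,\dots,c_j)$ in $V\cup\hat B$ of odd length $j\le T^2$, in which $c_i\in\hat B$ for all odd $i$ and no element of $V$ is repeated. A \emph{path} with this pattern is a sequence of distinct vertices $v_0,\dots,v_j\in V\setminus X$ such that $\{v_{i-1},v_i,c_i\}$ is an edge of $\hat H$ for all $i$. These edges are called \emph{odd} or \emph{even} according to the parity of $i$. A pattern is \emph{abundant} if it has at least $\gamma n$ paths.
\end{definition}

\begin{lemma}\label{lem:single}
For every $u\in V$, some pattern of the form $(\hat b,u,\hat b')$ is abundant.
\end{lemma}

\begin{proof}
Call $v$ and $v'$ \emph{partners} if $(b,\{v,v'\})$ is a flag for some $b\in B_0$. At most $(1+K\beta)|X|\le4Kn/\beta$ vertices lie in $X$ or have a partner in $X$. So at least $n/(2K)$ flags $(u,\{v_1,v_2\})$ have a pair that avoids these vertices. By (B2), each of $v_1,v_2$ has at least $\beta/K^2\ge3$ partners. Hence $v_1,v_2$ extends to a path $v_0,v_1,v_2,v_3$ with one of $\beta^2$ patterns of the required form. One of these patterns is abundant.
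\end{proof}

The following lemma is the heart of the proof. In its application, $U$ is the set of uncovered vertices, $a$ records the imbalance in the use of the copies, and $\sigma$ is the gradient of a potential.

\begin{lemma}\label{lem:profit}
Let $U\subseteq V\setminus X$, and let $a\in\R^V$ be supported on $B$. Suppose that $y=\one_U+a$ satisfies $y\in\calR(H)$ and $y(V)=0$, and that $N=|U|+\|a\|_1\ge N_0$. Let $\sigma:U\cup\hat B\to[-1,1]$ satisfy
\begin{equation}\label{eq:sigma}
\sum_{u\in U}\sigma(u)+\sum_{b\in B}a(b)\sigma(\hat b)\ge N/2.
\end{equation}
Then some abundant pattern $(c_1,\dots,c_j)$ with entries in $U\cup\hat B$ satisfies $\sum_i(-1)^i\sigma(c_i)\ge7$.
\end{lemma}

\begin{proof}
We construct an approximate circulation and follow it with a random walk. For flags $(u,p)$ with $u\in U$ and flags $(b,p)$ with $b\in B$, put
\[
\zeta(u,p)=\frac{x(u,p)}N,\qquad\zeta(\hat b,p)=\frac{a(b)x(b,p)+\tilde z_y(b,p)}N.
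\]
We regard $(\hat b,p)$ as a flag of colour $\hat b$. By Lemma~\ref{lem:flow} and (B1),
\begin{equation}\label{eq:zeta}
\sum_p\zeta(u,p)=\frac1N,\qquad\sum_p\zeta(\hat b,p)=\frac{a(b)}N,\qquad\|\partial\zeta\|_1=\frac{\|\partial\tilde z_y-\partial z_y\|_1}N\le\ve.
\end{equation}
Put $w_u=1/N$ and $w_{\hat b}=|a(b)|/N+1/\beta$. Then $|\zeta(c,p)|\le Kw_c/n$ and $\sum_cw_c\le3$.

\medskip\noindent\emph{The walk.} The states are the pairs $(v,\xi)\in V\times\{-1,1\}$. A \emph{move} from $(v,\xi)$ along a flag $(c,\{v,v'\})$ has sign $\xi$, leads to $(v',-\xi)$, and earns $\xi\sigma(c)$. Let $\kappa=1/(3K^2)$. There are two kinds of step from $(v,\xi)$.
\begin{itemize}
\item A \emph{steered step} moves along each flag $(c,p)$ with $c\in U\cup\hat B$ and $v\in p$ with probability $\kappa n\max\{\xi\zeta(c,p),0\}$.
\item A \emph{neutral step} moves along each flag $(\hat b,p)$ with $b\in B_0$ and $v\in p$ with probability $\kappa nx(b,p)/\beta$.
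\end{itemize}
With the remaining probability, the state does not change. In either step, a given move of colour $c$ has probability at most $w_c/(3K)$, and at most $K$ moves of that colour leave or enter a given state. So the steps are well defined, and their transition matrices have column sums at most $2$. Start at a uniformly random state and run $T$ rounds, each consisting of one steered step followed by $T-1$ neutral steps. The neutral steps serve to prevent self-intersections.

\medskip\noindent\emph{The expected earning.} A neutral step preserves the uniform distribution, and from that distribution it earns zero on average. A steered step from the uniform distribution changes the probability of $(v,\xi)$ by $-\frac\kappa2\xi\,\partial\zeta(v)$. By \eqref{eq:sigma} and \eqref{eq:zeta}, it earns on average
\[
\kappa\sum_{(c,p)}\zeta(c,p)\sigma(c)\ge\kappa/2.
\]
Markov steps do not increase $\ell_1$-distance, so the law of the walk is always within $T\ve$ of uniform. Therefore the expected total earning is at least $\kappa T/2-T^3\ve\ge11$.

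\medskip\noindent\emph{Failures.} We bound the probabilities of four events.
\begin{enumerate}[(i)]
\item The walk visits $X$. This has probability at most $(T^2+1)(2/\beta^2+T\ve)$.
\item In some round, the walk stays at one vertex outside $X$ during all the neutral steps. By (B2), this has probability at most $T(1-\kappa)^{T-1}$.
\item Some colour in $U$ is used twice. This has probability at most $T^4/N_0$.
\item The walk is at the same vertex at two times, and makes a neutral move in between. Fix the two times and the time of that move, and condition on the history before the move. The move leads to any given state with probability at most $1/\beta$. The product of the transition matrices of the subsequent steps has column sums at most $2^{T^2}$, and there are two target states. So this event has probability at most $T^62^{T^2+1}/\beta$.
\end{enumerate}
These bounds add up to at most $T^{-2}$. Call the walk \emph{successful} if none of the events occurs and it earns at least $9$. The earning never exceeds $T^2$, so $11\le9+1+T^2\,\mathbb P(\text{success})$. Thus the walk is successful with probability at least $T^{-2}$. In a successful walk, one of any two consecutive moves is neutral, by (i) and (ii). So, by (iv), its moves trace a sequence of distinct vertices outside $X$.

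\medskip\noindent\emph{The pattern.} The probability that the moves have a given initial sign, given colours $c_1,\dots,c_j$ and a given vertex sequence is at most $2^{T^2}(2n)^{-1}\prod_iw_{c_i}$. The sum of $\prod_iw_{c_i}$ over both signs and all colour sequences of length at most $T^2$ is at most $3^{T^2+1}$. Hence, for some initial sign and colour sequence, successful walks trace at least $T^{-2}6^{-T^2-1}n\ge K^2\gamma n$ different vertex sequences.

Delete the first move if its sign is positive, and do the same with the last move. The remaining moves earn at least $7$, and at least $\gamma n$ different vertex sequences remain. The signs now alternate, beginning and ending with $-1$. Since $\zeta(u,p)\ge0$ for $u\in U$, all negative moves have colours in $\hat B$. So the remaining colours form the required pattern.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

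We prove the following statement, which does not involve the threshold $n/3$.

\begin{theorem}\label{thm:spectral}
If $(H,x)$ is well-conditioned, then $H$ has a matching that misses $O(1)$ vertices.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there is a sequence of linear $3$-graphs along which $\min\{\delta(H),n/3\}-\nu(H)\to\infty$. Then $n\to\infty$. Lemma~\ref{lem:pad}, with the largest admissible $d$, gives a sequence of critical $3$-graphs in which the number of vertices missed by a largest matching tends to infinity. By Lemma~\ref{lem:core} and Theorem~\ref{thm:spectral}, this number is bounded along a subsequence, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
We use the constants and notation of Section~\ref{sec:paths}. We start from a family of edges that overuses the copies of the vertices of $e_0$ and so has too many edges. Each later operation spends one of the surplus edges.

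\medskip\noindent\emph{Step 1: planting clone edges.} Each vertex of $V$ lies in $O(1)$ clone edges. Let each vertex independently select at most one of them, each with probability $n^{-\alpha}$. A clone edge $p\cup\{\hat b\}$ is \emph{planted} if both vertices of $p$ select it. The pairs of the planted edges are disjoint; let $R$ be their union. Call a path planted if all its odd edges are planted. This event depends only on the selections at $v_0,\dots,v_j$, and it has probability $n^{-\alpha(j+1)}\ge n^{-1/10}$.

A vertex lies on $O(1)$ paths with a given pattern, so an abundant pattern has $\Omega(n)$ paths with disjoint vertex sequences. There are $n^{O(1)}$ patterns. By the Chernoff bound and Markov's inequality, we can fix an outcome in which $|R|=O(n^{1-2\alpha})$ and
\begin{equation}\label{eq:planted}
\text{every abundant pattern has $\Omega(n^{9/10})$ disjoint planted paths.}
\end{equation}
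Let $m_b$ be the number of planted edges at $\hat b$. The pattern $(\hat b)$ is abundant, so $m_b=\Omega(n^{9/10})$.

\medskip\noindent\emph{Step 2: absorbers and a large matching.} Let $s_0=\lceil n^{4/5}\rceil$, and put $t_b=m_b-s_0\one_{e_0}(b)$ for $b\in B$. Let $P_b$ be the family of pairs $p\subseteq R$ such that $p\cup\{\hat b\}$ is a clone edge. By (B3), we can apply Lemma~\ref{lem:clone} to each $b\in B$ in turn, with $P_b$ and $t_b$. This gives pairwise disjoint sets $A_b\subseteq V\setminus R$. Put $V^*=V\setminus\bigcup_bA_b$.

Write $\equiv$ for congruence modulo $\calR(H)$. We have $\one_V\equiv0$, and $\one_p\equiv-\one_{\{b\}}$ for every flag $(b,p)$. The union of $A_b$ and the pairs of $t_b$ planted edges at $\hat b$ is matchable, so $\one_{A_b}\equiv t_b\one_{\{b\}}$. Hence
\begin{equation}\label{eq:balance}
\one_{V^*}\equiv-\sum_bt_b\one_{\{b\}},\qquad\one_{V^*\setminus R}\equiv\sum_b(m_b-t_b)\one_{\{b\}}=s_0\one_{e_0}\equiv0.
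\end{equation}
By Corollary~\ref{cor:delete}, $H[V^*\setminus R]$ has a matching $M_1$ that misses at most $n^{3/4}$ of its vertices.

\medskip\noindent\emph{Step 3: packings and switches.} A \emph{packing} is a set $M$ of edges of $\hat H[V^*\cup\hat B]$ that covers each vertex of $V^*$ at most once, and whose clone edges have their pairs in $R$. For a packing $M$, let $U$ be the set of uncovered vertices of $V^*$, and let $d_M(\hat b)$ be the number of edges at $\hat b$. Define
\[
s=|M|-\frac13\Bigl(|V^*|+\sum_bt_b\Bigr),\qquad a(b)=t_b-d_M(\hat b)+s\one_{e_0}(b)\quad(b\in B),
\]
with $a=0$ outside $B$, and put $y=\one_U+a$. Counting incidences gives $3|M|=|V^*|-|U|+\sum_bd_M(\hat b)$, so $y(V)=0$. Also $\one_U\equiv\one_{V^*}+\sum_bd_M(\hat b)\one_{\{b\}}$, so \eqref{eq:balance} gives $y\equiv s\one_{e_0}\equiv0$. Thus every packing satisfies the two conditions on $y$ in Lemma~\ref{lem:profit}.

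We start with the packing that consists of $M_1$ and the planted edges. For it, $|U|\le n^{3/4}$ and $a=(s-s_0)\one_{e_0}$, and so $s=s_0-|U|/3$. We use two operations, each of which lowers $s$ by exactly one.
\begin{itemize}
\item To \emph{switch} along an abundant pattern with entries in $U\cup\hat B$, take a planted path with this pattern whose odd edges are all still in $M$, and replace its odd edges by its even edges. The result is a packing. The entries of the pattern in $U$ become covered, and the two end vertices of the path, which lie outside $X$, become uncovered.
\item To \emph{drop}, remove from $M$ an edge of $M_1$ that avoids $X$.
\end{itemize}
We will perform at most $s_0$ operations in total, each removing $O(1)$ edges. So by \eqref{eq:planted} a suitable path is always available. A drop is always possible too, since $\Omega(n)$ edges of $M_1$ avoid $X$.

First, for each $u\in U\cap X$, switch along a pattern given by Lemma~\ref{lem:single}. After these switches we have $|U|+\|a\|_1=O(n^{3/4})$ and $s\ge s_0/2$. From then on, $U\cap X=\emptyset$.

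\medskip\noindent\emph{Step 4: descent.} Let $\Lambda=(T^2+3)^2$ and $\psi(t)=\sqrt{t^2+\Lambda^2}$. Then $|\psi'|\le1$, $0\le\psi''\le1/\Lambda$ and $t\psi'(t)\ge|t|-\Lambda$. Put
\[
N=|U|+\|a\|_1,\qquad\Phi=|U|+\sum_{b\in B}\psi(a(b)),
\]
so that $N\le\Phi\le N+\Lambda|B|$. While $s\ge1$, we do the following.

If $N<N_0$, we drop. This raises $\Phi$ by at most $6$.

If $N\ge N_0$, let $\sigma(u)=1$ for $u\in U$ and $\sigma(\hat b)=\psi'(a(b))$ for $b\in B$. The left side of \eqref{eq:sigma} is at least $N-\Lambda|B|\ge N/2$. So Lemma~\ref{lem:profit} gives a pattern $(c_1,\dots,c_j)$, and we switch along it. Then $|U|$ changes by $2-\sum_{i:\,c_i\in U}(-1)^i$, and $a(b)$ changes by $-\one_{e_0}(b)-\sum_{i:\,c_i=\hat b}(-1)^i$. By Taylor's theorem, the change in $\Phi$ is at most
\[
2+3-\sum_i(-1)^i\sigma(c_i)+\frac{(T^2+3)^2}{2\Lambda}\le-1.
\]

This process starts with $\Phi=O(n^{3/4})$ and runs for $\Omega(n^{4/5})$ operations. So $N<N_0$ at some time, and $\Phi\le N_0+\Lambda|B|+6$ at all later times. At the end $0\le s<1$, and therefore $|U|=O(1)$ and $d_M(\hat b)=t_b+O(1)$ for every $b\in B$.

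Finally, for each $b\in B$, the pairs of the edges of $M$ at $\hat b$ form a family $P_b'\subseteq P_b$ of $t_b+O(1)$ disjoint pairs. Replace these edges by the matching in $H[A_b\cup\bigcup P'_b]$ given by Lemma~\ref{lem:clone}. As $|B|=O(1)$, the result is a matching of $H$ that misses $O(1)$ vertices.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Our proof passes to subsequences and gives no explicit value of $C$. We do not know whether every linear $3$-graph satisfies $\nu(H)\ge\min\{\delta(H),\lfloor n/3\rfloor\}-1$. This would contain Montgomery's theorems~\cite{Mont} with their exact constants.

The minimum degree condition was used only in Section~\ref{sec:reg}, to produce a well-conditioned pair. It would be interesting to remove the spectral assumptions from Theorem~\ref{thm:spectral}. This would show that every regular linear $3$-graph of degree at least $\ve n$ has a matching that misses $O_\ve(1)$ vertices.

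For $k\ge4$ we have shown that the error term in Question~\ref{ques:main} is unbounded, but we have not determined its order. There remains a large gap between Theorem~\ref{thm:general} and Proposition~\ref{prop:lower}. The first open case is whether every linear $4$-graph with $\delta(H)\ge n/4$ has a matching that misses $O(\log n)$ vertices.

\end{document}
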